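\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{Exponential and double exponential blow-up\\ in the Keller-Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every dimension $d\ge3$ the parabolic-elliptic Keller-Segel system with Neumann conditions has smooth solutions which blow up faster than any power of $T-t$. In the unit ball of $\R^3$, every mass $M>16\pi^2$ carries a solution for which $\log\|\rho(t)\|_{L^\infty}$ is of order $(T-t)^{-1}$. The mass $M=16\pi^2$ carries a global solution for which $\log\|\rho(t)\|_{L^\infty}$ is of order $e^{12\pi t}$. The density concentrates on a thin ring that drifts to the boundary, while the line tension of the ring balances the attraction of the wall.
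\end{abstract}

\section{Introduction}

This paper is about the speed at which singularities can form in the Keller-Segel system
\begin{equation}\label{eq:KS}
\p_t\rho-\Delta\rho+\Div(\rho\nabla u)=0,\qquad -\Delta u=\rho-\bar\rho .
\end{equation}
We take it in the classical form of J\"ager and Luckhaus~\cite{JL}. The domain $\Omega\subset\R^d$ is smooth and bounded, with outer normal $\nu$, and
\[
\p_\nu\rho=\p_\nu u=0\quad\text{on }\p\Omega .
\]
The initial density $\rho_0$ is smooth and positive. The mass $M=\int_\Omega\rho$ is conserved, and $\bar\rho=M/|\Omega|$.

Our aim is to prove that for $d\ge3$ the maximum of $\rho$ can grow like $\exp(c/(T-t))$ before a finite blow-up time $T$, and like $\exp(ce^{\bar\rho t})$ along a global solution.

\medskip
\textbf{A priori estimates for the Keller-Segel system.} System~\eqref{eq:KS} describes cells that diffuse and climb the gradient of a signal they emit~\cite{KS}. It also describes self-gravitating Brownian particles. Its regularity is governed by $\|\rho(t)\|_{L^\infty}$. For instance, with a Dirichlet condition on $u$, Elbar~\cite{Elbar} turns a bound on this norm into $W^{1,p}$ bounds, double exponential in time, and into strong convergence of the JKO scheme. The $L^\infty$ bound itself comes from smallness of the datum in $L^{d/2}$, as in~\cite{CPZ}. For large data it fails, and one would like to know how badly it can fail.

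\medskip
\textbf{Blow-up rates.} Comparison with $y'=y^2$ gives $\|\rho(t)\|_{L^\infty}\ge(T-t)^{-1}$. Blow-up is of type I if this is the true order, and of type II otherwise. In the plane, the stable rate is $(T-t)^{-1}e^{\sqrt{2|\log(T-t)|}}$, and there are unstable rates $(T-t)^{-j}$ up to logarithms~\cite{HV,RS,CGMN1}. For $d\ge3$ the known mechanisms include the following.
\begin{itemize}[itemsep=1pt]
\item Self-similar blow-up is of type I~\cite{BCKSV,GS}. For $3\le d\le9$ it is the only possibility for radially decreasing solutions of finite mass; see~\cite{CS} and the references there.
\item Imploding spherical shells have the rate $(T-t)^{-2(d-1)/d}$~\cite{HMV,CGMN2}.
\item For $d\ge11$, a concentrating steady state gives a discrete family of powers of $T-t$~\cite{MS,HQSW}.
\item In $\R^3$, the mass can collapse on a circle at the stable planar rate~\cite{HNS,BDDM}.
\end{itemize}
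To our knowledge, every blow-up rate found so far for this system is bounded by a power of $(T-t)^{-1}$. Unbounded global solutions are also known. At the planar critical mass, the maximum grows like $\log t$ in the plane for data with finite second moment~\cite{BC}, and like $e^{c\sqrt t}$ for radial data in a disc with Dirichlet potential~\cite{KaS}. See~\cite{NS} for $d\ge10$. We know of no earlier example of double exponential growth.

The geometry of our solutions is closest to that of the rings in~\cite{HNS,BDDM}. Concentration in codimension two near a boundary also appears in~\cite{AP} for steady states. Del Pino, Musso and Wei~\cite{DMW} found type II blow-up on a circle approaching the boundary for a semilinear heat equation, with a polynomial rate.

\medskip
\textbf{A ring held by its own tension.} We first describe the mechanism formally. Let $\Omega$ be the unit ball and $k=d-2$. Consider a ring (a $k$-sphere) of radius $R=1-h$ in the equatorial plane, on top of a constant background $f$. Its cross-section is the planar steady state
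\[
Q_\lambda(x)=\frac{8\lambda^2}{(\lambda^2+|x|^2)^2},\qquad \int_{\R^2}Q_\lambda=8\pi,\qquad \lambda\ll h\ll1 .
\]
The mirror image of the ring in the wall pulls it outwards. Its own attraction acts as a line tension and pulls it inwards. This gives
\begin{equation}\label{eq:formal}
\dot R\approx\frac2h-\frac{2k}R\log\frac1\lambda .
\end{equation}
On the other hand, a thin ring persists only if its mass per unit $k$-volume stays extremely close to $8\pi$. Its radius is therefore determined by its mass. It absorbs the background at the relative rate $f$, so that $k\dot R/R\approx f$.

The ring thus reaches the wall at bounded speed, and the two large terms in~\eqref{eq:formal} must cancel. Since the tension is only logarithmic in $\lambda$, this requires
\[
\log\|\rho\|_{L^\infty}\approx2\log\frac1\lambda\approx\frac2{kh}\approx\frac2{f\,(T-t)} .
\]
A proof has to deal with three difficulties.
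\begin{itemize}
\item \textbf{Difficulty 1: Instability.} A ring that is too thin moves inwards, becomes supercritical, and gets thinner. A ring that is too thick does the opposite. We measure the mass with Gaussian weights at many scales, show that both departures are transversal, and select the solution by a shooting argument in $\lambda$.
\item \textbf{Difficulty 2: $L^\infty$ estimates near the critical mass.} The cross-section is subcritical only by an exponentially small amount. We need an $L^\infty$ bound that is polynomial in the inverse of this deficit. It comes from an isoperimetric argument on the level sets.
\item \textbf{Difficulty 3: Exchange of mass with the background.} If the ring could shed mass quickly, its mass would no longer fix its radius. A maximum principle shows that its tail keeps the decay $|x|^{-4}$, with no loss in the exponent.
\end{itemize}

\subsection{Main results}

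Let $d\ge3$ and $k=d-2$. We write points of $\R^d$ as $(x',z)\in\R^{d-1}\times\R$ and set $r=|x'|$. A set or a function is \emph{symmetric} if it depends only on $r$ and $|z|$. Throughout, $\Omega$ is a smooth, bounded, connected, symmetric open set. After a dilation, the outermost points of $\overline\Omega\cap\{z=0\}$ form the equator
\[
\mathcal E=\{r=1,\ z=0\}\subset\p\Omega .
\]
We set
\[
\omega=\mathcal H^{d-2}(\mathcal E),\qquad M_*=8\pi\omega .
\]
In dimension three, $M_*=16\pi^2$.

\begin{thm}[Exponential blow-up]\label{thm:finite}
Let $M>M_*$ and $\alpha=(M-M_*)/|\Omega|$. There is a smooth positive initial datum of mass $M$ whose solution of~\eqref{eq:KS} blows up at a finite time $T$ and satisfies
\[
\exp\Big(\frac1{4\alpha(T-t)}\Big)\le\|\rho(t)\|_{L^\infty}\le\exp\Big(\frac9{\alpha(T-t)}\Big)\qquad\text{for all }0\le t<T .
\]
\end{thm}

At the mass $M_*$, the ring has to absorb the whole background in order to reach the wall. This takes an infinite time.

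\begin{thm}[Double exponential growth]\label{thm:infinite}
Let $M=M_*$. There are a constant $a>0$ and a smooth positive initial datum of mass $M$ whose solution of~\eqref{eq:KS} is global, smooth, and satisfies
\[
\exp\Big(\frac a4e^{\bar\rho t}\Big)\le\|\rho(t)\|_{L^\infty}\le\exp\big(9a\,e^{\bar\rho t}\big)\qquad\text{for all }t\ge0 .
\]
\end{thm}

In the unit ball of $\R^3$ the exponent is $\bar\rho=12\pi$. The construction also describes the singularity.

\begin{corollary}\label{cor:shape}
Let $T\le\infty$ be the lifespan of the solution constructed for either theorem. Then $\rho=\rho_1+\rho_2$, where $\rho_2$ is bounded on $[0,T)\times\Omega$ and
\[
\rho_1(t)\rightharpoonup8\pi\,\mathcal H^{d-2}|_{\mathcal E}\quad\text{as measures when }t\to T .
\]
Moreover, for every $p>1$ there is $c>0$ such that $\|\rho(t)\|_{L^p}\ge c\|\rho(t)\|_{L^\infty}^{c}$. In particular the critical norm $\|\rho(t)\|_{L^{d/2}}$ also grows at an exponential, respectively double exponential, rate.
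\end{corollary}

\begin{remark}
The formal computation suggests the constant $2$ in place of $1/4$ and $9$. We do not prove this, but we do obtain the balance of forces in~\eqref{eq:formal} after averaging in time; see Remark~\ref{rem:average}. The solutions are found by shooting and we make no claim of stability. The Neumann condition on $u$ is used in an essential way, since a Dirichlet wall repels the ring. We do not know whether such rates occur in $\R^d$, or with the boundary condition of~\cite{Elbar}.
\end{remark}

\textbf{Structure of the paper.} Section~\ref{sec:ineq} proves two inequalities that do not depend on the construction. One concerns the interaction kernel tested against a Gaussian, and the other is the level set estimate. Section~\ref{sec:construction} contains the construction. We define a trapped regime, derive $L^\infty$ estimates and a maximum principle in it, and compute the evolution of the Gaussian masses. We then show that one solution never leaves this regime.

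\medskip
\textbf{Notations.} Symmetric functions are viewed as functions of $x=(r,z)$ on the meridian section $D\subset\{r>0\}$ of $\Omega$, and $e_r=(1,0)$. Discs $B(x,s)$ and the measure $\diff x$ are planar. Integrals over subsets of $\Omega$ are $d$-dimensional, so that $\int_\Omega g=\omega\int_Dg\,r^k\diff x$. The planar Laplacian is $\Delta_2$, and $\Delta=\Delta_2+\frac kr\p_r$. We write
\[
\phi_\sigma(x)=e^{-|x|^2/\sigma},\qquad\phi=\phi_1 .
\]
We fix a smooth nonincreasing function $\chi_0$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The positive constants $c$, $C$, and those implicit in $O(\cdot)$, depend only on $\Omega$ and $M$.

\section{Two inequalities near the critical mass}\label{sec:ineq}

When the planar equation is tested against $\phi$, the nonlinear term produces the kernel
\[
q(x,y)=\frac{(x-y)\cdot(\xi(x)-\xi(y))}{|x-y|^2},\qquad\xi(x)=x\phi(x).
\]
This kernel is the basis of Wei's monotonicity formula~\cite{Wei}. We need a finer description of it, for measures that are close to a Dirac mass at the origin.

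\begin{lemma}[Gaussian kernel]\label{lem:kernel}
Let $\mathcal R(x,y)=q(x,y)-\phi(x)\phi(y)+\xi(x)\cdot\xi(y)$. For $x\ne y$ in $\R^2$ with $|x|\le|y|$,
\begin{equation}\label{eq:R1}
|\mathcal R(x,y)|\le C\frac{|x|}{|y|}e^{-|x|^2/2}.
\end{equation}
If in addition $|y|\le1$, then
\begin{equation}\label{eq:R2}
-C|y|^4\le\mathcal R(x,y)\le C|y|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\mathcal R(0,y)=0$, and $|\nabla_x\mathcal R|\le C/|y|$ for $|x|\le|y|/2$. This gives~\eqref{eq:R1} when $|x|\le\min(1,|y|/2)$. If $1\le|x|\le|y|/2$, each of the three terms of $\mathcal R$ is bounded by $C|x|\phi(x)/|y|$. If $|y|/2\le|x|\le|y|$, the identity
\[
q(x,y)=\frac{\phi(x)+\phi(y)}2-\frac{(|y|^2-|x|^2)(\phi(x)-\phi(y))}{2|x-y|^2}
\]
gives $|\mathcal R|\le C(1+|x|^2)\phi(x)$. This proves~\eqref{eq:R1}.

For~\eqref{eq:R2}, write $\xi(x)=x-x|x|^2+\xi_5(x)$ with $|D\xi_5(x)|\le C|x|^4$. By expansion,
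\[
(x-y)\cdot(x|x|^2-y|y|^2)=|x-y|^2\big(|x|^2+|y|^2+x\cdot y\big)-2(x\wedge y)^2 .
\]
Also $\phi(x)\phi(y)-\xi(x)\cdot\xi(y)=1-|x|^2-|y|^2-x\cdot y+O(|y|^4)$. Hence
\[
\mathcal R(x,y)=\frac{2(x\wedge y)^2}{|x-y|^2}+O(|y|^4),
\]
and the first term lies between $0$ and $2|x|^2$.
\end{proof}

The second inequality is a local and quantitative form of the symmetrization method, which was used for chemotaxis in~\cite{DNR}.

\begin{lemma}[Level set estimate]\label{lem:level}
Let $B\Subset D$ be a disc on which $0<r_-\le r\le r_+$, and let $\mathcal T\subset\Omega$ be the solid obtained by rotating it. Set $\mathfrak a=8\pi\omega\,r_-^{2k}r_+^{-k}$, and let $\kappa_0>0$, $0<\eta<1/2$. Let $\rho\ge0$ be a smooth symmetric solution of~\eqref{eq:KS} on $[t_0-\kappa_0^{-1},t_0]$ such that, on this interval,
\[
\rho<\kappa_0\ \text{ on }\p\mathcal T,\qquad\int_{\mathcal T}\rho\le\mathfrak a(1-2\eta).
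\]
Then $\rho(t_0)\le4\kappa_0/\eta^2$ in $\mathcal T$.
\end{lemma}

\begin{proof}
Let $K>\max(\kappa_0,\sup\rho)$. For $\kappa_0\le\kappa\le K$ we compare
\[
G(t,\kappa)=\int_{\mathcal T}(\rho-\kappa)_+\qquad\text{with}\qquad\bar G(t,\kappa)=\mathfrak a(1-\eta)(1-\theta)_+^2,
\]
where $\theta=\frac\eta2\sqrt{\kappa\kappa_0}\,(t-t_0+\kappa_0^{-1})$. Fix $\eps>0$. The function $\Psi=G-\bar G-\eps e^{Kt}$ is negative at the initial time and at $\kappa=K$. It is also negative at $\kappa=\kappa_0$, since $\theta\le\eta/2$ there. Suppose that it vanishes for the first time at $(t,\kappa)$.

The convex function $G(t,\cdot)$ is touched from above at $\kappa$ by a $C^1$ function, so it is differentiable there. Hence $\mathcal T\cap\{\rho=\kappa\}$ has measure zero, and the functions
\[
\mu(\kappa')=|\mathcal T\cap\{\rho>\kappa'\}|,\qquad F(\kappa')=-\int_{\mathcal T\cap\{\rho>\kappa'\}}\Delta\rho
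\]
are continuous at $\kappa$. Since $G(t,\kappa)>0$, we have $0<\mu(\kappa)=-\p_\kappa\bar G$. Thus $\theta<1$, and
\[
\mu(\kappa)=\mathfrak a(1-\eta)\frac{\theta(1-\theta)}\kappa,\qquad\p_\kappa^2\bar G=\mathfrak a(1-\eta)\frac\theta{2\kappa^2}.
\]

For almost every $\kappa'>\kappa_0$, the level set $\Sigma=\mathcal T\cap\{\rho=\kappa'\}$ is regular, and it does not meet $\p\mathcal T$. We use the coarea formula, the Cauchy-Schwarz inequality and the isoperimetric inequality in the meridian plane:
\[
-\mu'(\kappa')F(\kappa')\ge\int_\Sigma\frac1{|\nabla\rho|}\int_\Sigma|\nabla\rho|\ge\mathcal H^{d-1}(\Sigma)^2\ge\frac{\mathfrak a}2\mu(\kappa').
\]
It follows that $F(\kappa)\,\p_\kappa^2\bar G\ge\frac{\mathfrak a}2\mu(\kappa)$. Otherwise the second derivative of $G(t,\cdot)$ would exceed that of $\bar G(t,\cdot)$ by a positive constant near $\kappa$, and there could be no contact from above. We have shown that $F(\kappa)\ge\mathfrak a\kappa(1-\theta)$.

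The equation now gives
\begin{align*}
\p_tG&=-F+\kappa\int_{\mathcal T\cap\{\rho>\kappa\}}(\rho-\bar\rho)\le-F+\kappa(G+\kappa\mu)\\
&\le-\eta\mathfrak a\kappa(1-\theta)+\kappa\eps e^{Kt}.
\end{align*}
On the other hand, $\p_t\bar G=-\eta\mathfrak a(1-\eta)(1-\theta)\sqrt{\kappa\kappa_0}\ge-\eta\mathfrak a\kappa(1-\theta)$. Therefore $\p_t\Psi\le(\kappa-K)\eps e^{Kt}<0$, which is impossible at a first zero. Letting $\eps\to0$, we get $G\le\bar G$. Finally, $\bar G(t_0,\kappa)=0$ for $\kappa\ge4\kappa_0/\eta^2$.
\end{proof}

\section{Construction of the solutions}\label{sec:construction}

We prove both theorems at once. From now on $M\ge M_*$.

\subsection{Preliminaries and the trapped regime}

We use the classical local theory. Smooth data satisfying the boundary condition have a unique maximal classical solution. It depends continuously on the data, and it can be continued as long as it is bounded. Symmetry is preserved, and the comparison principle applies to
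\begin{equation}\label{eq:nondiv}
\p_t\rho-\Delta\rho+\nabla u\cdot\nabla\rho=\rho(\rho-\bar\rho),
\end{equation}
where $\nabla u$ is regarded as a given drift.

\medskip
\textbf{Scales.} To a radius $R<1$ we attach the point $X=(R,0)$ and the numbers
\[
h=1-R,\quad\Lambda=\frac1h,\quad\Gamma=\Lambda^{1/4},\quad\delta=e^{-\Lambda/(6k)},\quad\sigma_+=\frac\delta\Gamma,\quad\sigma_-=e^{-2\Lambda/k}.
\]
Note that $\Gamma\delta=\Gamma^2\sigma_+=\delta^2/\sigma_+$. The length $\delta$ will bound the thickness of the ring. We always have $h\le2h_0$, where $h_0$ is small depending on $\Omega$ and $M$, and $o(1)$ refers to $h_0\to0$. We constantly use that any power of $\Lambda$ times a positive power of $\delta$ is $o(1)$.

The normalized cross-section of the ring is the planar measure
\[
\diff n=\frac1{8\pi}\chi\rho\diff x,\qquad\chi(x)=\chi_0\big(|x-X|/\sqrt\delta\big).
\]
Its total mass is $N=n(\R^2)$, and the critical value is $N=1$. We define
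\[
m(\sigma,Y)=\int\phi_\sigma(x-Y)\diff n,\qquad m^*(\sigma)=\max_{Y\in\R^2}m(\sigma,Y),\qquad w=N-m(\sigma_+,X).
\]
The following two functions become positive when the ring is too thin, respectively too thick:
\begin{align*}
E_-&=\max_{\sigma_-\le\sigma\le\sigma_+}\big\{m^*(\sigma)-1+\sigma_--\Lambda^3(\sigma-\sigma_-)\big\},\\
E_+&=1-\delta-m(\sigma_+,X).
\end{align*}

\textbf{Initial data.} With $R=1-h_0$ and $0<\lambda\le\delta$, we take
\[
\rho_0(x)=f_0+\chi(x)Q_\lambda(x-X).
\]
The constant $f_0$ is chosen so that the mass is $M$. Then $f_0|\Omega|=M-M_*(1-h_0)^k+O(\sqrt\delta)$, so $ch_0\le f_0<\bar\rho$. Let $f(t)$ solve
\[
\dot f=f(f-\bar\rho),\qquad f(0)=f_0 .
\]
Then $0<f<\bar\rho$, and $\rho\ge f$ by comparison in~\eqref{eq:nondiv}.

In the next definition, $A\ge8$ is an absolute constant which is fixed in Proposition~\ref{prop:barrier}.

\begin{definition}\label{def:trapped}
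The solution is \emph{trapped} on $[0,t_0]$ if it exists on this interval and there is a continuous function $R(t)$, with $R(0)=1-h_0$, such that at every time of $[0,t_0]$:
\begin{enumerate}[label=(T\arabic*),start=0,itemsep=2pt]
\item $\int(r-R)\phi_{\sigma_+}(x-X)\diff n=0$;
\item $0<h\le2h_0$, $\ f\ge h^2$, and $\int_0^tf\le2kh_0$;
\item $\rho\le2f+4A\delta^2|x-X|^{-4}$ whenever $|x-X|\ge\frac12\sqrt{\sigma_+}$;
\item $w\le\Gamma\delta$;
\item $\|\rho\|_{L^\infty}\le e^{10\Lambda/k}$;
\item $E_-\le0$ and $E_+\le0$.
\end{enumerate}
\end{definition}

\begin{lemma}[Initial data]\label{lem:initial}
At $t=0$, for $0<\sigma\le\delta$,
\begin{equation}\label{eq:initial}
1-m(\sigma,X)\le\frac{\lambda^2}\sigma\log\Big(1+\frac\sigma{\lambda^2}\Big)\le\frac\lambda{\sqrt\sigma}.
\end{equation}
There are $\sigma_-^{3/2}\le\lambda_-<\lambda_+\le\delta$ such that \textup{(T0)--(T5)} hold at $t=0$ for all $\lambda\in[\lambda_-,\lambda_+]$, with $w\le C\delta$. Moreover $E_-=0$ for $\lambda=\lambda_-$, and $E_+=0$ for $\lambda=\lambda_+$.
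\end{lemma}

\begin{proof}
The mass of $Q_\lambda/8\pi$ outside $B(0,s)$ is $\lambda^2/(\lambda^2+s^2)$. Since $1-\chi^2\phi_\sigma(x-X)\le\min(1,|x-X|^2/\sigma)$, this gives~\eqref{eq:initial}. In particular $E_->0$ if $\lambda<\sigma_-^{3/2}$. For $\lambda=\delta$, the same formula gives $m(\sigma_+,X)\le1-c\Gamma\delta+C\sigma_+$, so $E_+>0$.

The density of $n$ is radially nonincreasing about $X$. Hence $m^*(\sigma)=m(\sigma,X)\le m(\sigma_+,X)$ for $\sigma\le\sigma_+$, and $E_-\ge0$ implies $E_+\le\sigma_--\delta<0$. Let $\lambda_+$ be the smallest zero of $E_+$, and let $\lambda_-$ be the largest zero of $E_-$ below $\lambda_+$. Then (T5) holds on $[\lambda_-,\lambda_+]$. Since $N\le1+C\delta$ and $E_+\le0$, we have $w\le C\delta$. The other conditions follow directly from the formula for $\rho_0$ and from $\sigma_-^{3/2}\le\lambda\le\delta$.
\end{proof}

\emph{Until the end of Section~\ref{sec:gauss}, we take $\lambda\in[\lambda_-,\lambda_+]$ and assume that the solution is trapped on $[0,t_0]$.}

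\subsection{The field of the ring and useful lemmas}

We start with direct consequences of the definition. By (T3) and (T5),
\begin{equation}\label{eq:N}
|N-1|+|m(\sigma_+,X)-1|\le C\Lambda^3\sigma_+ .
\end{equation}
By (T2),
\begin{equation}\label{eq:outside}
\rho\le C\Gamma^2\ \text{ if }|x-X|\ge\tfrac12\sqrt{\sigma_+},\qquad\rho\le C\ \text{ if }|x-X|\ge\sqrt\delta .
\end{equation}
Since $1-e^{-s}\ge\frac12\min(s,1)$ and $n$ is supported in $\overline{B(X,2\sqrt\delta)}$, (T3) gives
\begin{equation}\label{eq:moment}
\int\min\Big(\frac{|x-X|^2}{\sigma_+},1\Big)\diff n\le2\Gamma\delta,\qquad\int|x-X|\diff n\le C\delta .
\end{equation}
The planar potential of the cross-section is
\[
U(x)=4\int\log\frac1{|x-y|}\diff n(y).
\]
We split this integral at $|x-y|=\|\rho\|_{L^\infty}^{-1/2}$ and use~\eqref{eq:N} and (T4). This gives
\begin{equation}\label{eq:U}
0\le U\le2\log\|\rho\|_{L^\infty}+C\le C\Lambda\qquad\text{in }B(X,2\delta^{1/4}).
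\end{equation}
The next lemma identifies the two forces in~\eqref{eq:formal}.

\begin{lemma}[The field]\label{lem:field}
In $B(X,2\delta^{1/4})$ we have $\nabla u=\nabla U+b$, where
\begin{equation}\label{eq:b}
b=\Big(2\Lambda-\frac k{2R}U\Big)e_r+O(\Lambda^{1/8}).
\end{equation}
In particular $|b|\le C\Lambda$. Moreover,
\begin{equation}\label{eq:far}
\nabla u=-4\frac{x-X}{|x-X|^2}+O(\Lambda)\qquad\text{if }\sqrt{\sigma_+}\le|x-X|\le2\delta^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Near $(1,0)$ we have $D=\{r<1+g(z)\}$, with $g(0)=g'(0)=0$ by symmetry. Let $\zeta$ be a fixed cutoff, supported in this neighbourhood and equal to $1$ near $(1,0)$. With $x^*=(2-r,z)$, set
\[
V(x)=4\int\log\frac1{|x-y|}\,r_y^{k/2}\diff n(y),\qquad W(x)=V(x)+V(x^*),\qquad\tilde u=u-\zeta r^{-k/2}W .
\]
We have $\Delta(r^{-k/2}W)=r^{-k/2}\big(\Delta_2W-\frac{k(k-2)}{4r^2}W\big)$, and $-\Delta_2W=r^{k/2}\chi\rho$ in $D$. By~\eqref{eq:outside}, it follows that $|\Delta\tilde u|\le C(1+|W|)$. Hence $\|\Delta\tilde u\|_{L^{2d}(\Omega)}\le C$.

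We turn to the boundary values. Between the line $r=1$ and the curve $r=1+g(z)$, we have $|D^jW|\le C(h+|z|)^{-j}$ for $j=1,2,3$. On the line, $\p_rW=\p_r\p_zW=0$. Since $|g|\le Cz^2$ and $|g'|\le C|z|$, the function $\p_rW-g'\p_zW$ is bounded by $C$ along the curve, and its Lipschitz constant there is at most $C\Lambda$. Along the curve we also have $|W|\le C\log\Lambda$ and $|\nabla W|\le C\Lambda$. By interpolation, $\|\p_\nu\tilde u\|_{C^{0,1/10}(\p\Omega)}\le C\Lambda^{1/8}$. The standard estimate for the Neumann problem gives
\[
\|\nabla\tilde u\|_{L^\infty}\le C\big(\|\Delta\tilde u\|_{L^{2d}}+\|\p_\nu\tilde u\|_{C^{0,1/10}}\big)\le C\Lambda^{1/8}.
\]

Now let $x\in B(X,2\delta^{1/4})$. Since $(r_y/r)^{k/2}=1+O(|x-y|)$, we have
\[
\nabla(r^{-k/2}V)=\nabla U-\frac k{2R}Ue_r+O(1).
\]
For $y$ in the support of $n$, we have $|x^*-y|=|x-y^*|$ and $x-y^*=-2he_r+O(\delta^{1/4})$. Therefore $\nabla\big(r^{-k/2}V(x^*)\big)=2\Lambda e_r+O(\log\Lambda)$. This proves~\eqref{eq:b}.

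For~\eqref{eq:far}, let $s=|x-X|\ge\sqrt{\sigma_+}$. We compare $\nabla U(x)$ with $-4N(x-X)/s^2$. By~\eqref{eq:moment}, the part of $n$ in $B(X,s/2)$ contributes at most $C\delta/s^2\le C\Gamma$ to the difference. By~\eqref{eq:outside} and~\eqref{eq:moment}, the rest contributes at most $C\Gamma^2\sqrt\delta+C\Gamma\delta/s=o(1)$. Finally $|N-1|/s=o(1)$.
\end{proof}

We shall repeatedly use the usual symmetrization of the interaction term (see~\cite{SS}). For a Lipschitz vector field $Z$,
\begin{equation}\label{eq:sym}
\int Z\cdot\nabla U\diff n=-2\iint\frac{(Z(x)-Z(y))\cdot(x-y)}{|x-y|^2}\diff n(x)\diff n(y).
\end{equation}

\begin{lemma}[Test functions]\label{lem:test}
The derivative with respect to $R$ of the integral in \textup{(T0)} is $-1+o(1)$. The function $R$ is $C^1$, and $|\dot R|\le C\Lambda$. If $\psi(t,x)$ is $C^1$ in $t$ and $C^2$ in $x$, then
\begin{equation}\label{eq:test}
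\frac{\mathrm d}{\mathrm dt}\int\psi\diff n=\int\Big[\p_t\psi+\Delta_2\psi+\nabla u\cdot\nabla\psi-\p_r\Big(\frac{k\psi}r\Big)-\frac kr\psi\,\p_ru\Big]\diff n+\mathrm{Err},
\end{equation}
where $|\mathrm{Err}|\le C\sup\{|\psi|+\sqrt\delta|\nabla\psi|:\sqrt\delta\le|x-X|\le2\sqrt\delta\}$. In particular, if $\psi$ is independent of time, $s\le\sqrt\delta$, and $|D^j\psi|\le Cs^{-j}$ for $j\le2$, then
\begin{equation}\label{eq:lip}
\Big|\frac{\mathrm d}{\mathrm dt}\int\psi\diff n\Big|\le\frac C{s^2}.
\end{equation}
\end{lemma}

\begin{proof}
We differentiate the integral in (T0), including the dependence of $\sigma_+$ and $\chi$ on $R$. By~\eqref{eq:N}--\eqref{eq:moment}, the result is $-m(\sigma_+,X)+O(\Lambda^3\delta)=-1+o(1)$. The implicit function theorem shows that $R$ is $C^1$.

In the meridian plane the equation reads $\p_t\rho=\p_rj_r+\p_zj_z+\frac krj_r$, with $j=\nabla\rho-\rho\nabla u$. Testing against $\psi\chi$ gives~\eqref{eq:test}, where $\mathrm{Err}$ collects the terms with derivatives of $\chi$. These are supported in an annulus of area $C\delta$, in which $\rho\le C$ and $|\nabla u|\le C/\sqrt\delta$. This gives the stated bound on $\mathrm{Err}$, at first with an additional factor $1+\sqrt\delta|\dot R|$.

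Take $\psi=(r-R)\phi_{\sigma_+}(x-X)$. The left-hand side of~\eqref{eq:test} vanishes, and $\int\p_t\psi\diff n=(-1+o(1))\dot R$. We have $|\nabla\psi|\le C$ and $|D^2\psi|\le C|x-X|/\sigma_+$. By~\eqref{eq:sym}, \eqref{eq:moment} and $|b|\le C\Lambda$, the other integrals are $O(\Lambda)$. Hence $|\dot R|\le C\Lambda$, and the additional factor is bounded. Estimate~\eqref{eq:lip} follows from~\eqref{eq:test} and~\eqref{eq:sym}.
\end{proof}

It follows that $\Lambda$, $\delta$ and $\sigma_\pm$ have logarithmic time derivatives $O(\Lambda^3)$. On a time interval of length $\sigma_+$ they change by a factor $1+o(1)$, and $X$ moves by $o(\sqrt{\sigma_+})$. We use this without further mention. In particular, $\chi=1$ throughout such an interval on all the discs used in Lemma~\ref{lem:eps} and Proposition~\ref{prop:smooth}.

\subsection{\texorpdfstring{$L^\infty$}{L-infinity} estimates and maximum principle}

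The first estimate is a version of the classical $\eps$-regularity~\cite{SS}, with a linear dependence on the mass.

\begin{lemma}\label{lem:eps}
There are absolute constants $\eps_0<1<A_0$, independent of $A$, with the following property. At time $t_0$, let $|x_0-X|\le2\sqrt{\sigma_+}$, $0<s\le\sqrt{\sigma_+}$ and $0<\eps\le\eps_0$. Assume that $n(B(x_0,s))\le\eps$ at all times of $[(t_0-s^2)_+,t_0]$. If $t_0<s^2$, assume also that $\rho_0\le\eps s^{-2}$ in $B(x_0,s)$. Then
\[
\rho(t_0,x_0)\le A_0\eps s^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\mathfrak d(t,x)=s-\max(|x-x_0|,\sqrt{t_0-t})$. Let $(t_*,x_*)$ maximize $\mathfrak d^2\rho$ on $\{\mathfrak d\ge0,\ 0\le t\le t_0\}$. Set $H=\rho(t_*,x_*)$, $\mathfrak d_*=\mathfrak d(t_*,x_*)$ and $\ell=\min(\mathfrak d_*/2,H^{-1/2})$.

In the backward parabolic cylinder of radius $\ell$ at $(t_*,x_*)$, intersected with $\{t\ge0\}$, we have $\rho\le4H\le4\ell^{-2}$. In the cylinder of radius $\ell/2$ this gives $|\nabla U|\le2H\ell+8N/\ell$. Also $|b|+k/r\le1/\ell$. In this smaller cylinder,
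\[
\p_t\rho\le\Delta_2\rho+20\ell^{-1}|\nabla\rho|+4\ell^{-2}\rho .
\]
The local $L^1$--$L^\infty$ estimate for subsolutions~\cite{Lieb}, applied up to $t=0$ if necessary, gives $H\le C_1\eps\ell^{-2}$ with $C_1$ absolute. If $C_1\eps_0<1$, this excludes $\ell=H^{-1/2}$. Hence $\ell=\mathfrak d_*/2$, and $s^2\rho(t_0,x_0)\le\mathfrak d_*^2H\le4C_1\eps$.
\end{proof}

We can now convert a deficit of Gaussian mass at one time into an $L^\infty$ bound.

\begin{proposition}\label{prop:smooth}
At time $t_0$, let $0<\sigma\le\sigma_+$ and $0<\eta\le1/2$, and assume that $m^*(\sigma)\le1-\eta$. Then
\[
\|\rho(t_0)\|_{L^\infty}\le\Lambda^3\eta^{-3}\max(\eta^{-1},\sigma^{-1}).
\]
\end{proposition}

\begin{proof}
Set $s=\Lambda^{-1}\min(\eta,\sqrt{\eta\sigma})$. It suffices to prove that $\|\rho(t_0)\|_{L^\infty}\le C\eta^{-2}s^{-2}$. By~\eqref{eq:lip},
\begin{equation}\label{eq:past}
m^*(\sigma)\le1-\tfrac34\eta\qquad\text{at all times of }[(t_0-s^2)_+,t_0].
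\end{equation}

Suppose first that $t_0<s^2$. By~\eqref{eq:past}, \eqref{eq:initial} and $\lambda\ge\lambda_-$, we have $\eta\le C\Lambda\lambda^2/\sigma$. Thus $\|\rho_0\|_{L^\infty}\le C\lambda^{-2}\le C\Lambda^{-1}s^{-2}$. Comparison with $y'=y^2$ gives $\|\rho(t_0)\|_{L^\infty}\le s^{-2}$.

Suppose now that $t_0\ge s^2$. Let $x_0$ be a maximum point of $\rho(t_0)$. By~\eqref{eq:outside} we may assume that $|x_0-X|\le\sqrt{\sigma_+}$. From~\eqref{eq:past},
\begin{equation}\label{eq:flat}
n(B(x_0,s))\le e^{s^2/\sigma}\big(1-\tfrac34\eta\big)\le1-\tfrac12\eta\qquad\text{on }[t_0-s^2,t_0].
\end{equation}
Cut $B(x_0,s)\setminus B(x_0,s/2)$ into $J=\lceil2/\eps_0\rceil$ concentric annuli of equal width. One of them has $n$-mass at most $\eps_0/2$ at time $t_0$. Let $B$ be the disc bounded by its middle circle.

Apply~\eqref{eq:lip} to a cutoff supported in this annulus. For a small constant $c$, the $s/(8J)$-neighbourhood of $\p B$ has mass at most $\eps_0$ on $[t_0-2cs^2,t_0]$. Lemma~\ref{lem:eps}, with radius $\sqrt c\,s$, gives
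\[
\rho<\kappa_0:=\frac{A_0}{cs^2}\qquad\text{on }[t_0-\kappa_0^{-1},t_0]\times\p B .
\]
With the notation of Lemma~\ref{lem:level}, \eqref{eq:flat} and $s\le\eta/\Lambda$ give
\[
\int_{\mathcal T}\rho\le\mathfrak a(1+Cs)\big(1-\tfrac12\eta\big)\le\mathfrak a\big(1-\tfrac14\eta\big).
\]
That lemma yields $\rho(t_0,x_0)\le C\eta^{-2}s^{-2}$.
\end{proof}

\begin{corollary}\label{cor:size}
On $[0,t_0]$,
\begin{equation}\label{eq:size}
\frac\Lambda{3k}-C\le\log\|\rho\|_{L^\infty}\le\frac{8\Lambda}k+3\log\Lambda .
\end{equation}
In particular \textup{(T4)} holds strictly.
\end{corollary}

\begin{proof}
By~\eqref{eq:moment}, $n(B(X,C\delta))\ge1/2$. Hence $\|\rho\|_{L^\infty}\ge c\delta^{-2}$. Since $E_-\le0$, Proposition~\ref{prop:smooth} applies at every time with $\sigma=\eta=\sigma_-$.
\end{proof}

Outside the core we use a maximum principle.

\begin{proposition}\label{prop:barrier}
Take $A=16000A_0$, and let $\gamma(t)=3\int_0^tf\le6kh_0$. On $[0,t_0]$,
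\begin{equation}\label{eq:barrier}
\rho\le(1+\gamma)f+2A\delta^2|x-X|^{-4}\qquad\text{if }|x-X|\ge\tfrac12\sqrt{\sigma_+}.
\end{equation}
In particular \textup{(T2)} holds strictly.
\end{proposition}

\begin{proof}
\underline{Step 1: The inner annulus.} Let $\frac12\sqrt{\sigma_+}\le|x_0-X|\le\sqrt{\sigma_+}$. We apply Lemma~\ref{lem:eps} with $s=\frac14\sqrt{\sigma_+}$ and $\eps=1000\Gamma\delta$. During the relevant time interval, the disc $B(x_0,s)$ stays at distance at least $\frac15\sqrt{\sigma_+}$ from $X$. By~\eqref{eq:moment}, its mass is less than $\eps$. If the interval reaches $t=0$, then $\rho_0\le10^4\Gamma^2\le\eps s^{-2}$ on this disc, because $\lambda\le\delta$. We obtain
\[
\rho(x_0)\le A\Gamma^2\le A\delta^2|x_0-X|^{-4}.
\]

\underline{Step 2: A supersolution.} Now write $s=|x-X|$. In the region $s\ge\sqrt{\sigma_+}$, set
\[
\beta=\frac{A\delta^2}{s^4}\Big(2+\frac{\log s}{\log(1/\delta)}\Big),\qquad\tilde\chi=\chi_0(s/\delta^{1/4}),\qquad P=(1+\gamma)f+\tilde\chi\beta .
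\]
The bracket lies in $[1,2]$ on the support of $\tilde\chi$. Let $\mathcal L=\p_t-\Delta+\nabla u\cdot\nabla$. We claim that
\begin{equation}\label{eq:super}
\mathcal LP\ge P(P-\bar\rho).
\end{equation}
The constant part $f_+=(1+\gamma)f$ satisfies
\[
\dot f_+-f_+(f_+-\bar\rho)=\big(3-\gamma(1+\gamma)\big)f^2\ge h^4 .
\]
A direct computation gives $\p_s^2\beta+\frac5s\p_s\beta=-4A\delta^2s^{-6}/\log(1/\delta)$. Let $s\le\delta^{1/4}$. By~\eqref{eq:far} and Lemma~\ref{lem:test},
\[
\mathcal L\beta\ge\frac\beta{s^2}\Big(\frac{12k}\Lambda-C\Lambda s-C\Lambda^3s^2\Big)\ge\frac\beta{\Lambda s^2}.
\]
Since $s^2(\beta+2f_+)\le C\Gamma\delta+C\sqrt\delta$, this exceeds the additional nonlinear term $\beta(\beta+2f_+)$. For $\delta^{1/4}\le s\le2\delta^{1/4}$, every term containing $\beta$ is $O(\delta^2s^{-6})=O(\sqrt\delta)$, which is less than $h^4$. This proves~\eqref{eq:super}.

We have $\rho\le P$ at $t=0$, and on $s=\sqrt{\sigma_+}$ by Step~1. Both functions satisfy the Neumann condition on $\p\Omega$. The comparison principle gives $\rho\le P$.
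\end{proof}

This estimate determines the motion of the ring.

\begin{proposition}\label{prop:motion}
There is a $C^1$ function $\Theta$ on $[0,t_0]$ such that
\begin{equation}\label{eq:motion}
\Theta=kh\,(1+O(h_0)),\qquad\dot\Theta=-f\,(1+O(h_0)).
\end{equation}
Moreover,
\begin{equation}\label{eq:f}
f|\Omega|=(M-M_*+M_*kh)(1+O(h_0)).
\end{equation}
In particular \textup{(T1)} holds strictly.
\end{proposition}

\begin{proof}
The excess $\varrho=\rho-f\ge0$ solves $\p_t\varrho=\Delta\varrho-\Div(\varrho\nabla u)+f\varrho$. Let $\mathfrak m=\int_\Omega\tilde\chi\varrho$, with $\tilde\chi$ as above. By~\eqref{eq:N} and~\eqref{eq:outside},
\[
\mathfrak m=M_*R^k+O(\sqrt\delta).
\]
For $|x-X|\ge\delta^{1/4}$, estimate~\eqref{eq:barrier} and $f\ge h^2$ give $\varrho\le Ch_0f$. On the support of $\nabla\tilde\chi$, which has volume $O(\sqrt\delta)$, we have $|\nabla u|\le C\delta^{-1/4}$. Therefore
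\[
\dot{\mathfrak m}=f\mathfrak m+\int_\Omega\varrho\,(\p_t\tilde\chi+\Delta\tilde\chi+\nabla u\cdot\nabla\tilde\chi)=f\mathfrak m+O(h_0f).
\]
The function $\Theta=\log(M_*/\mathfrak m)$ satisfies~\eqref{eq:motion}. Conservation of mass gives $M=f|\Omega|+\mathfrak m+O(h_0f)$, and~\eqref{eq:f} follows.

Finally, \eqref{eq:motion} gives $h\le(1+o(1))h_0$ and $\int_0^tf\le(1+o(1))kh_0$, while~\eqref{eq:f} gives $f\ge ch$.
\end{proof}

\subsection{Evolution of the Gaussian masses}\label{sec:gauss}

Let $\sigma(t)$ and $Y(t)$ be $C^1$, with $|\dot\sigma|\le C\Lambda^3\sigma$. We write $m=m(\sigma,Y)$ and
\[
v=\int\frac{|x-Y|^2}\sigma\phi_\sigma(x-Y)\diff n,\qquad\mathcal U=\int U\phi_\sigma(x-Y)\diff n,\qquad\mathcal P=\frac kR\Big(\frac k{2R}\mathcal U-2\Lambda\Big).
\]
The quantity $\mathcal P$ is proportional to the tension minus the attraction of the wall. It is the rate at which the radial motion compresses the ring.

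\begin{proposition}\label{prop:gauss}
Assume that at time $t_0$ we have $\sigma_-\le\sigma\le\sigma_+$ and
\begin{gather}
\int(x-Y)\phi_\sigma(x-Y)\diff n=0,\qquad|m-1|\le\Lambda^4\sigma,\label{eq:H1}\\
\int_{B(Y,s)}\min\Big(\frac{|x-Y|^2}\sigma,1\Big)\diff n\le\Lambda^4s^2\qquad\text{for all }s\ge\sqrt\sigma.\label{eq:H2}
\end{gather}
Then, at time $t_0$,
\begin{equation}\label{eq:Ulower}
\mathcal U\ge4\log\frac1\sigma-C\log\Lambda
\end{equation}
and
\begin{equation}\label{eq:gauss}
\frac v\sigma-C\Gamma\le\dot m-\frac{4(m-1)}\sigma-\mathcal P\le\frac{Cv}\sigma+C\Gamma .
\end{equation}
\end{proposition}

\begin{proof}
Since $m\ge1/2$, \eqref{eq:moment} forces $|Y-X|\le2\sqrt{\sigma_+}$. In this proof we write $\hat x=(x-Y)/\sqrt\sigma$, and $\phi_\sigma$ stands for $\phi_\sigma(x-Y)$. The measure $n$ is supported in $B(Y,3\sqrt\delta)$. Summing~\eqref{eq:H2} over dyadic annuli gives
\begin{equation}\label{eq:dyadic}
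v\le C\Lambda^4\sigma,\qquad\int|\hat x|e^{-|\hat x|^2/2}\diff n\le C\Lambda^2\sqrt\sigma,\qquad\int_{|\hat x|\ge1}\frac{\diff n}{|\hat x|}\le C\Lambda^4\sqrt{\sigma\delta}.
\end{equation}

\underline{Step 1: Lower bound on the potential.} Let $L(x)=\log(\Lambda+|x-Y|/\sigma)$. On the support of $n$ we have $L\le C\Lambda$. By~\eqref{eq:H2}, the set $\{|x-Y|\ge\Lambda^4\sigma\}$ has mass at most $C\Lambda^{-4}$. Hence
\[
\int L^2\diff n\le C\log^2\Lambda .
\]
Since $\log|x-y|\le\log\sigma+L(x)+L(y)$, we get from~\eqref{eq:N}
\begin{equation}\label{eq:Upoint}
U(x)\ge4\log\frac1\sigma-CL(x).
\end{equation}
Integration against $\phi_\sigma\diff n$ gives~\eqref{eq:Ulower}.

\medskip
\underline{Step 2: The tension is almost constant across the ring.} We claim that for some number $U_0$,
\begin{equation}\label{eq:cov}
\int|x-Y|\,|U-U_0|\,\phi_\sigma\diff n\le C\big(\sigma+\sqrt{\sigma v}\log\Lambda\big).
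\end{equation}
There are two cases.

Suppose that $m^*(\sigma^2/\Lambda^2)\le1-\Lambda^{-2}$. Proposition~\ref{prop:smooth} gives $\|\rho\|_{L^\infty}\le\Lambda^{11}\sigma^{-2}$. By~\eqref{eq:U} and~\eqref{eq:Upoint}, we have $|U-U_0|\le CL$ with $U_0=4\log(1/\sigma)$. The Cauchy-Schwarz inequality gives~\eqref{eq:cov}.

Otherwise, by~\eqref{eq:N}, there is a disc $B'$ of radius $\sigma/\Lambda$ whose complement has mass at most $C\Lambda^{-2}$. We use~\eqref{eq:H1}, and separate the pairs of points that both lie in $B'$ from the others:
\[
m\int|x-Y|\phi_\sigma\diff n\le\iint|x-y|\phi(\hat x)\phi(\hat y)\diff n\diff n\le\frac C\Lambda\big(\sigma+\sqrt{\sigma v}\big).
\]
Since $|U|\le C\Lambda$, \eqref{eq:cov} holds with $U_0=0$.

\medskip
\underline{Step 3: The planar terms.} We apply~\eqref{eq:test} to $\psi=\phi_\sigma$. By~\eqref{eq:sym}, and since $\int\xi(\hat x)\diff n=0$,
\[
\int(\Delta_2\phi_\sigma+\nabla U\cdot\nabla\phi_\sigma)\diff n=\frac4\sigma\Big(v-m+m^2+\iint\mathcal R(\hat x,\hat y)\diff n\diff n\Big).
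\]
Here $m^2-m=m-1+o(\sigma)$. By~\eqref{eq:R2}, the pairs with $|\hat x|,|\hat y|\le1/\Lambda$ contribute between $-C\Lambda^{-2}v$ and $Cv$ to the double integral. By~\eqref{eq:R1} and~\eqref{eq:dyadic}, the contribution of the other pairs is bounded in absolute value by
\[
C\Lambda^2\sqrt\sigma\,\big(\Lambda^3v+\Lambda^4\sqrt{\sigma\delta}\big)=o(\sigma).
\]
The planar terms therefore lie between $\big(4(m-1)+3v\big)/\sigma-1$ and $\big(4(m-1)+Cv\big)/\sigma+1$.

\medskip
\underline{Step 4: The remaining terms.} The term containing $\dot Y$ vanishes by~\eqref{eq:H1}, so $\int\p_t\phi_\sigma\diff n=v\dot\sigma/\sigma=o(1)$. Also $\mathrm{Err}=O(1)$, because $Y$ is at distance at least $\sqrt\delta/2$ from the support of $\nabla\chi$.

By~\eqref{eq:H1}, we may subtract a constant vector from $b$ in $\int b\cdot\nabla\phi_\sigma\diff n$. From~\eqref{eq:b} and~\eqref{eq:cov},
\[
\Big|\int b\cdot\nabla\phi_\sigma\diff n\Big|+\Big|\int\p_r\Big(\frac{k\phi_\sigma}r\Big)\diff n\Big|\le C+C\Lambda^{1/8}\sqrt{v/\sigma}.
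\]
For $|\hat x|\le|\hat y|$ we have $|\phi(\hat x)-\phi(\hat y)|\le C|\hat x-\hat y|\min(|\hat y|,|\hat y|^{-1})$. Hence, by~\eqref{eq:sym} and~\eqref{eq:dyadic},
\[
\Big|\int\frac kr\phi_\sigma\,\p_rU\diff n\Big|\le C+C\sqrt{v/\sigma}.
\]
Finally, \eqref{eq:b} gives
\begin{equation}\label{eq:force}
-\int\frac kr\phi_\sigma\,b\cdot e_r\diff n=\mathcal P+O(\Lambda^{1/8}).
\end{equation}
The errors of this step add up to at most $C\Lambda^{1/8}(1+\sqrt{v/\sigma})\le v/\sigma+C\Gamma$. Together with Step~3, this proves~\eqref{eq:gauss}.
\end{proof}

The pair $(\sigma_+,X)$ satisfies~\eqref{eq:H1}--\eqref{eq:H2} at all times. This follows from (T0), the evenness in $z$, \eqref{eq:N} and~\eqref{eq:moment}. For this pair we have $v\le w$. Moreover, \eqref{eq:test} with $\psi=1$, together with~\eqref{eq:sym}, \eqref{eq:force} and $\Lambda w=o(1)$, gives
\begin{equation}\label{eq:Ndot}
\dot N=\mathcal P+O(\Gamma).
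\end{equation}

\begin{lemma}\label{lem:w}
On $[0,t_0]$ we have $w<\Gamma\delta/2$. In particular \textup{(T3)} holds strictly.
\end{lemma}

\begin{proof}
This holds at $t=0$ by Lemma~\ref{lem:initial}. Suppose that $w=\Gamma\delta/2$ at some first time, and use the pair $(\sigma_+,X)$. We split the integral $w=\int(1-\phi_{\sigma_+}(x-X))\diff n$ at $|x-X|^2=4A\sigma_+$, and use (T2) outside:
\[
w\le e^{4A}v+\tfrac18\Gamma\delta+C\delta .
\]
Thus $v\ge c\Gamma\delta=c\Gamma^2\sigma_+$. We subtract~\eqref{eq:gauss} from~\eqref{eq:Ndot}, and use $1-m\le\delta=\Gamma\sigma_+$. The terms $\mathcal P$ cancel, and
\[
\dot w\le-c\Gamma^2+C\Gamma<-1 .
\]
Since $\frac{\mathrm d}{\mathrm dt}(\Gamma\delta)=o(1)$, this is a contradiction.
\end{proof}

Conditions (T1)--(T4) all hold strictly, so the solution can leave the trapped regime only through (T5). By Lemma~\ref{lem:test}, $R$ extends uniquely a little beyond $t_0$ as a solution of (T0). Hence $E_\pm$ are defined there.

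\begin{proposition}[Transversal exits]\label{prop:exit}
The numbers $E_-(t_0)$ and $E_+(t_0)$ do not both vanish. If one of them vanishes, then the corresponding function is positive on an interval $(t_0,t_0+\eps)$.
\end{proposition}

\begin{proof}
By~\eqref{eq:N} and~\eqref{eq:moment}, the function $Z\mapsto m(\sigma_+,X+\sqrt{\sigma_+}Z)$ differs from $\phi$ by $o(1)$ in $C^2(\R^2)$. By (T0) and evenness, it has a critical point at $0$. This point is then its global maximum, so
\begin{equation}\label{eq:max}
m^*(\sigma_+)=m(\sigma_+,X).
\end{equation}
If $E_-=0$, then $m^*(\sigma_+)\ge1-\sigma_-$ since $m^*$ is nondecreasing. Hence $E_+<0$.

\medskip
\underline{Step 1: The ring is too thick.} Assume that $E_+(t_0)=0$, and use the pair $(\sigma_+,X)$. By~\eqref{eq:max}, Proposition~\ref{prop:smooth} applies with $\sigma=\sigma_+$ and $\eta=\delta$. It gives $\|\rho\|_{L^\infty}\le\Lambda^4\delta^{-4}$. By~\eqref{eq:U},
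\[
\frac k{2R}\mathcal U\le\frac{4k}R\log\frac1\delta+C\log\Lambda\le\Lambda .
\]
Thus $\mathcal P\le-k\Lambda$. Since $m<1$ and $v\le\Gamma^2\sigma_+$, \eqref{eq:gauss} gives $\dot m\le-k\Lambda+C\Lambda^{1/2}$. Therefore $\dot E_+=-\dot m+o(1)>0$.

\medskip
\underline{Step 2: The ring is too thin.} Assume that $E_-(t_0)=0$, and let $(\sigma,Y)$ achieve the maximum. Then
\[
m(\sigma,Y)-1=\Lambda^3(\sigma-\sigma_-)-\sigma_- ,
\]
and $Y$ maximizes $m(\sigma,\cdot)$. This gives~\eqref{eq:H1}.

To check~\eqref{eq:H2}, let $s\ge\sqrt\sigma$. If $\sigma':=2s^2\le\sigma_+$, maximality gives $m(\sigma',Y)-m(\sigma,Y)\le\Lambda^3\sigma'$. The function $\phi_{\sigma'}-\phi_\sigma$ is nonnegative, and it is at least $c\min(|x|^2/\sigma,1)$ for $|x|\le s$. So~\eqref{eq:H2} holds in this case. If $2s^2>\sigma_+$, the left-hand side of~\eqref{eq:H2} is at most $2(N-m(\sigma,Y))\le C\Lambda^3\sigma_+$, and~\eqref{eq:H2} holds again.

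Write $\sigma=\sigma_-^{1-\vartheta}\sigma_+^\vartheta$. Keep $\vartheta\in[0,1]$ and $Y$ fixed, and let $\sigma$ depend on time through $\sigma_\pm$. The function
\[
e(t)=m(\sigma,Y)-1+\sigma_--\Lambda^3(\sigma-\sigma_-)
\]
satisfies $e\le E_-$, $e(t_0)=0$ and $\dot e=\dot m+o(1)$. By~\eqref{eq:gauss},
\[
\dot e(t_0)\ge\frac{4(m-1)}\sigma+\mathcal P-C\Gamma .
\]
If $\sigma\ge2\sigma_-$, the first term is at least $\Lambda^3$, while $\mathcal P\ge-C\Lambda$. If $\sigma\le2\sigma_-$, the first term is at least $-4$, and~\eqref{eq:Ulower} gives $\frac k{2R}\mathcal U\ge4\Lambda-C\log\Lambda$, so that $\mathcal P\ge k\Lambda$. In both cases $\dot e(t_0)>0$.
\end{proof}

\subsection{Proof of the main results}

\begin{proposition}\label{prop:shoot}
For some $\lambda\in[\lambda_-,\lambda_+]$, the solution is trapped on $[0,t_0]$ for every $t_0$ smaller than its lifespan $T$.
\end{proposition}

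\begin{proof}
Let $S_\pm$ be the set of $\lambda\in[\lambda_-,\lambda_+]$ for which the solution is trapped on some interval $[0,t_1]$ with $E_\pm(t_1)=0$. By Lemma~\ref{lem:initial}, $\lambda_\pm\in S_\pm$. By Proposition~\ref{prop:exit}, such a time $t_1$ is the last trapped time, and $S_-\cap S_+=\emptyset$.

We first show that any $\lambda\notin S_-\cup S_+$ has the required property. Let $T'$ be the supremum of its trapped times, and suppose that $T'<T$. Then $\rho$ is bounded on $[0,T']$, so $h$ is bounded from below by~\eqref{eq:size}. Thus $R$ is Lipschitz, and the solution is trapped on $[0,T']$. At $T'$, conditions (T1)--(T4) hold strictly, by Corollary~\ref{cor:size}, Propositions~\ref{prop:barrier} and~\ref{prop:motion}, and Lemma~\ref{lem:w}. So does (T5), by the choice of $\lambda$. The solution is then trapped a little beyond $T'$, which is a contradiction.

Next, $S_-$ is relatively open. Let $\lambda\in S_-$, with exit time $t_1$. By Proposition~\ref{prop:exit}, there is $t_2>t_1$ close to $t_1$ such that
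\[
E_+<0\ \text{ on }[0,t_2],\qquad E_-(t_2)>0 .
\]
The solution on $[0,t_2]$ depends continuously on $\lambda$. So does the function $R$ defined by (T0), by Lemma~\ref{lem:test} and the implicit function theorem. The two inequalities therefore persist for $\lambda'$ close to $\lambda$. For such $\lambda'$, the solution leaves the trapped regime before $t_2$, and $\lambda'\notin S_+$. By the previous paragraph, $\lambda'\in S_-$.

The same argument shows that $S_+$ is relatively open. Since $[\lambda_-,\lambda_+]$ is connected, it is not the union of $S_-$ and $S_+$. This is Wa\.zewski's principle in its simplest form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $M>M_*$, and take the solution of Proposition~\ref{prop:shoot}. By~\eqref{eq:f}, $f=\alpha(1+O(h_0))$. By~\eqref{eq:motion}, the positive function $\Theta$ decreases at the rate $\alpha(1+O(h_0))$. Hence $T<\infty$.

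The density is then unbounded as $t\to T$. By~\eqref{eq:size}, $h$ tends to zero along a sequence of times. Since $\Theta$ is monotone, $\Theta\to0$. Integrating~\eqref{eq:motion} from $t$ to $T$ gives
\[
kh(t)=\alpha(T-t)(1+O(h_0)).
\]
We insert this in~\eqref{eq:size} and take $h_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Let $M=M_*$, and take the solution of Proposition~\ref{prop:shoot}. Now~\eqref{eq:f} reads $f=\bar\rho\,kh\,(1+O(h_0))$. The equation for $f$ and (T1) give $f(t)=f_0e^{-\bar\rho t}(1+O(h_0))$. Thus
\[
h(t)=h_0e^{-\bar\rho t}(1+O(h_0)).
\]
By~\eqref{eq:size}, the density is bounded on bounded time intervals, so $T=\infty$. The stated bounds follow from~\eqref{eq:size}, with $a=1/(kh_0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shape}]
Take $\rho_1=\chi\rho$ and $\rho_2=(1-\chi)\rho$. Then $\rho_2\le C$ by~\eqref{eq:outside}. As $t\to T$ we have $h\to0$ and $N\to1$. So $n$ converges to the unit Dirac mass at $(1,0)$, which is the claim on $\rho_1$.

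Since $n(B(X,C\delta))\ge1/2$, H\"older's inequality gives $\|\rho\|_{L^p}\ge c\delta^{-2(1-1/p)}$. By~\eqref{eq:size}, $\|\rho\|_{L^\infty}$ is bounded by a fixed power of $1/\delta$. This proves the last statement.
\end{proof}

\begin{remark}\label{rem:average}
Integrate~\eqref{eq:Ndot} over a time interval of length $h^3$, and use~\eqref{eq:N}. The mean of $\mathcal P$ on this interval is $O(\Gamma)$. Hence the mean of $\mathcal U$ is $\frac4{kh}(1+O(h^{3/4}))$, which is the balance predicted by~\eqref{eq:formal}. With~\eqref{eq:U}, this gives
\[
\limsup_{t\to T}\ kh(t)\log\|\rho(t)\|_{L^\infty}\ge2 .
\]
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AP} O.~Agudelo and A.~Pistoia, \emph{Boundary concentration phenomena for the higher-dimensional Keller-Segel system}, Calc. Var. Partial Differential Equations 55 (2016); arXiv:1603.06445.

\bibitem{BCKSV} M.~P. Brenner, P.~Constantin, L.~P. Kadanoff, A.~Schenkel and S.~C. Venkataramani, \emph{Diffusion, attraction and collapse}, Nonlinearity 12 (1999), 1071--1098.

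\bibitem{BC} F.~Buseghin and C.~Collot, \emph{Determination of the long-time dynamics for the 2D Keller-Segel equation at critical mass}, arXiv:2606.20866.

\bibitem{BDDM} F.~Buseghin, J.~D\'avila, M.~del Pino and M.~Musso, \emph{Finite-time blow-up for the three dimensional axially symmetric Keller-Segel system}, arXiv:2508.08103.

\bibitem{CS} L.~D. Chabi and P.~Souplet, \emph{Sharp macroscopic blow-up behavior for the parabolic-elliptic Keller-Segel system in dimensions $n\ge3$}, arXiv:2601.14469.

\bibitem{CGMN1} C.~Collot, T.-E. Ghoul, N.~Masmoudi and V.~T. Nguyen, \emph{Refined description and stability for singular solutions of the 2D Keller-Segel system}, Comm. Pure Appl. Math. 75 (2022), 1419--1516.

\bibitem{CGMN2} C.~Collot, T.-E. Ghoul, N.~Masmoudi and V.~T. Nguyen, \emph{Collapsing-ring blowup solutions for the Keller-Segel system in three dimensions and higher}, J. Funct. Anal. 285 (2023); arXiv:2112.15518.

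\bibitem{CPZ} L.~Corrias, B.~Perthame and H.~Zaag, \emph{Global solutions of some chemotaxis and angiogenesis systems in high space dimensions}, Milan J. Math. 72 (2004), 1--28.

\bibitem{DMW} M.~del Pino, M.~Musso and J.~Wei, \emph{Geometry driven type II higher dimensional blow-up for the critical heat equation}, J. Funct. Anal. 280 (2021); arXiv:1710.11461.

\bibitem{DNR} J.~I. D\'iaz, T.~Nagai and J.-M. Rakotoson, \emph{Symmetrization techniques on unbounded domains: application to a chemotaxis system on $\R^N$}, J. Differential Equations 145 (1998), 156--183.

\bibitem{Elbar} C.~Elbar, \emph{Sobolev estimates for the Keller-Segel system and applications to the JKO scheme}, arXiv preprint, October 2024.

\bibitem{GS} I.~Glogi\'c and B.~Sch\"orkhuber, \emph{Stable singularity formation for the Keller-Segel system in three dimensions}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{HMV} M.~A. Herrero, E.~Medina and J.~J.~L. Vel\'azquez, \emph{Finite-time aggregation into a single point in a reaction-diffusion system}, Nonlinearity 10 (1997), 1739--1754.

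\bibitem{HV} M.~A. Herrero and J.~J.~L. Vel\'azquez, \emph{Singularity patterns in a chemotaxis model}, Math. Ann. 306 (1996), 583--623.

\bibitem{HNS} T.~Y. Hou, V.~T. Nguyen and P.~Song, \emph{Axisymmetric type II blowup solutions to the three-dimensional Keller-Segel system}, arXiv:2502.19775.

\bibitem{HQSW} T.~Y. Hou, X.~Qin, P.~Song and Z.~Wang, \emph{On the stability of type II blowup for the Keller-Segel system in high dimensions}, arXiv:2609.16467.

\bibitem{JL} W.~J\"ager and S.~Luckhaus, \emph{On explosions of solutions to a system of partial differential equations modelling chemotaxis}, Trans. Amer. Math. Soc. 329 (1992), 819--824.

\bibitem{KaS} N.~I. Kavallaris and P.~Souplet, \emph{Grow-up rate and refined asymptotics for a two-dimensional Patlak-Keller-Segel model in a disk}, SIAM J. Math. Anal. 40 (2009), 1852--1881.

\bibitem{KS} E.~F. Keller and L.~A. Segel, \emph{Initiation of slime mold aggregation viewed as an instability}, J. Theoret. Biol. 26 (1970), 399--415.

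\bibitem{Lieb} G.~M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{MS} N.~Mizoguchi and T.~Senba, \emph{Type-II blowup of solutions to an elliptic-parabolic system}, Adv. Math. Sci. Appl. 17 (2007), 505--545.

\bibitem{NS} Y.~Naito and T.~Senba, \emph{Infinite time blow-up of solutions to the classical Keller-Segel model of chemotaxis in higher dimensions}, arXiv:2608.29522.

\bibitem{RS} P.~Rapha\"el and R.~Schweyer, \emph{On the stability of critical chemotactic aggregation}, Math. Ann. 359 (2014), 267--377.

\bibitem{SS} T.~Senba and T.~Suzuki, \emph{Chemotactic collapse in a parabolic-elliptic system of mathematical biology}, Adv. Differential Equations 6 (2001), 21--50.

\bibitem{Wei} D.~Wei, \emph{Global well-posedness and blow-up for the 2-D Patlak-Keller-Segel equation}, J. Funct. Anal. 274 (2018), 388--401.

\end{thebibliography}

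\end{document}
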